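\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\hdim}{hdim}
\DeclareMathOperator{\hspec}{hspec}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pr}{pr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Sets that occur as Hausdorff spectra]{On the sets that occur as Hausdorff spectra of finitely generated pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

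\begin{abstract}
We determine which sets are Hausdorff spectra of infinite finitely generated pro-$p$ groups with respect to the standard filtration series: they are exactly the Suslin subsets of $[0,1]$ that contain $0$ and $1$. For every prime $p$, each such set is the spectrum of one $2$-generated pro-$p$ group, simultaneously for the $p$-power series, the iterated $p$-power series, the Frattini series, the dimension subgroup series and the lower $p$-series.

In particular, the spectrum can be a Cantor set, the set of all rationals in $[0,1]$, or a non-Borel set, and every finite set between $\{0,1\}$ and $[0,1]$ is the spectrum of a group that is not $p$-adic analytic. We also show that finiteness of the spectrum depends on the choice of the standard series.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and let $G$ be an infinite finitely generated pro-$p$ group. A \emph{filtration series} $\mathcal S$ of $G$ is a descending chain of open normal subgroups $S_n(G)$ with trivial intersection. It defines a metric on $G$, and by work of Abercrombie~\cite{Ab94} and of Barnea and Shalev~\cite{BaSh97} the resulting Hausdorff dimension of a closed subgroup $H$ is
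\[
 \hdim^{\mathcal S}_G(H)=\varliminf_{n\to\infty}\den_n(H),\quad\text{where}\quad
 \den_n(H)=\frac{\log|HS_n(G):S_n(G)|}{\log|G:S_n(G)|}.
\]
The set $\hspec^{\mathcal S}(G)\subseteq[0,1]$ of the dimensions of all closed subgroups is the \emph{Hausdorff spectrum} of $G$. Most attention has been paid to five \emph{standard series}: the $p$-power series $\mathcal P$, with terms $G^{p^n}$; the iterated $p$-power series $\mathcal P^*$ and the Frattini series $\mathcal F$, which start at $S_0(G)=G$ and iterate the operations $H\mapsto H^p$ and $H\mapsto\Phi(H)$; the dimension subgroup series $\mathcal D$, with terms $D_n(G)$; and the lower $p$-series $\mathcal L$, with terms $P_1(G)=G$ and $P_{n+1}(G)=P_n(G)^p[P_n(G),G]$.

For these series, $p$-adic analytic groups have finite spectra consisting of rational numbers; see \cite{BaSh97,KlThZu19,HeKlTh24}. At the other extreme, non-abelian free pro-$p$ groups have spectrum $[0,1]$ for $\mathcal F$ and $\mathcal D$, by \cite{GaGaKl20}, and for $\mathcal L$, by \cite{HeKlTh25}. The spectrum of a soluble group that is not $p$-adic analytic contains an interval for $\mathcal P$, $\mathcal F$ and $\mathcal D$; see \cite{KlThZu19}. A more intricate shape was found by Klopsch and Thillaisundaram~\cite{KlTh19}: the $\mathcal L$-spectrum of the pro-$p$ wreath product $C_p\mathbin{\hat\wr}\Z_p$ is the union of $[0,1/2]$ and a countable dense subset of $[1/2,1]$. A guiding question has been whether a finite spectrum forces $G$ to be $p$-adic analytic; see \cite[Prob.~1]{BaSh97} and \cite[Prob.~1.4]{KlThZu19}.

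Much more freedom is available if the filtration may be tailored to the purpose. De las Heras, Klopsch and Thillaisundaram \cite[Thm.~1.3]{HeKlTh25} realised every finite set $\{0,1\}\subseteq X\subseteq[0,1]$ as the spectrum of $\Z_p\oplus\Z_p$ for a suitable non-standard series. We show that whatever can be achieved with an arbitrary filtration, on an arbitrary group, is already achieved by the standard series, and we identify the sets concerned. A \emph{Suslin set}, also called an analytic set, is a continuous image of a Polish space; every Borel set is of this kind.

\begin{theorem}\label{thm:main}
For every prime $p$ and every $X\subseteq[0,1]$ the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is a Suslin set containing $0$ and $1$.
\item[(b)] $X$ is the Hausdorff spectrum of some infinite countably based profinite group with respect to some filtration series.
\item[(c)] There is a $2$-generated pro-$p$ group $G$, not $p$-adic analytic, such that
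\[
 \hspec^{\mathcal S}(G)=X\qquad\text{for every }\mathcal S\in\{\mathcal P,\mathcal P^*,\mathcal F,\mathcal D,\mathcal L\}.
\]
\end{enumerate}
\end{theorem}

We stress that the spectrum ranges over \emph{all} closed subgroups. The sets $\{0,1/\sqrt2,1\}$ and $\Q\cap[0,1]$, the middle-third Cantor set and certain non-Borel sets all occur. The case of finite $X$ includes a negative answer to the question above, for each standard series.

It was also asked in \cite[Prob.~1.4(1)]{KlThZu19} whether a spectrum that is finite for one standard series is finite for the others. Our groups show that this fails as well.

\begin{theorem}\label{thm:depends}
For every Suslin set $\{0,1\}\subseteq X\subseteq[0,1]$ there is a finitely generated pro-$p$ group $G$ with $\hspec^{\mathcal P}(G)=X$ and $\hspec^{\mathcal L}(G)=[0,1]$.
\end{theorem}

The group in Theorem~\ref{thm:main} is an inverse limit of extensions of $\Z_p\mathbin{\hat\wr}\Z_p$. Nearly all of its size lies in layers made of congruence subgroups of $\mathrm{SL}_3$. Each layer is attached so that every subgroup of large rank in an earlier finite quotient must contain almost all of the layer, while the earlier terms of the standard series remain unchanged. Selected subgroups are exempted from selected layers, and this lowers their density by a prescribed amount.

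Several ideas have antecedents. Prescribing a lower limit through dips at separate levels is the mechanism behind \cite[Thm.~1.3]{HeKlTh25}. The infinitely many independent relations of a wreath product were exploited for Hausdorff spectra in \cite{KlTh19,HeKl22}, and our way of trading unwanted relations for such deep ones is inspired by Rips~\cite{Ri82}. Ershov and Jaikin-Zapirain~\cite{ErJa13} control subgroups by a different limiting process, based on weighted deficiency. The passage from pairs of factors to a full product in Section~\ref{sec:forcing} is a graded form of an argument of Ribet~\cite{Ri76}.

\medskip
\noindent\textit{Notation.} Subgroups are closed, homomorphisms are continuous, modules are right modules, and logarithms are to base $p$. We write $d(G)$ for the minimal number of generators of $G$ and $\exp(G)$ for its exponent. The \emph{rank} of $G$ is the supremum of $d(H)$ over all $H\le G$. Free pro-$p$ products are denoted by $\amalg$. For background on pro-$p$ groups we refer to \cite{DDMS99}.

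\medskip
\noindent\textit{Organisation.} Section~\ref{sec:thin} produces extensions that barely affect the standard series. Section~\ref{sec:relation} deals with lifts of subgroups to such extensions. The main technical result is proved in Section~\ref{sec:forcing}, and Section~\ref{sec:step} turns it into an inductive step. Both theorems are deduced in Section~\ref{sec:spectra}.

\section{Thin extensions}\label{sec:thin}

We treat the five standard series together. Statements involving $S_n$ are meant for each of them. The \emph{scale} of the index $n$ is
\[
 Q=Q(n)=\begin{cases}p^n&\text{for }\mathcal P,\mathcal P^*,\\ 2^n&\text{for }\mathcal F,\\ n&\text{for }\mathcal D,\mathcal L.\end{cases}
\]
We put $\ell_n(G)=\log|G:S_n(G)|$, and we fix once and for all
\[
 r=3p.
\]
Epimorphisms map $S_n$ onto $S_n$. Let $\phi_n=1+t+\dots+t^{p^n-1}$ for $\mathcal P,\mathcal P^*,\mathcal F$, and $\phi_n=(t-1)^n$ for $\mathcal D,\mathcal L$. Then $\deg\phi_n\le Q^p$, and modulo $p$ the polynomial $\phi_n$ is a power of $t-1$. If $g,b,t\in G$ and the conjugates $b^{t^i}$ commute pairwise, then
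\begin{equation}\label{eq:basic}
 g^{p^n}\in S_n(G)\qquad\text{and}\qquad b^{\phi_n}\in S_n(G);
\end{equation}
for the first three series use $(tb)^{p^n}=t^{p^n}b^{\phi_n}$. In particular, the group
\[
 E=\Z_p\mathbin{\hat\wr}\Z_p=\Z_p[\![\gen t]\!]\rtimes\gen t
\]
satisfies $\ell_n(E)\le2Q^{p+1}=o(Q^r)$.

\begin{definition}
A \emph{marked group} is a finitely generated pro-$p$ group $G$ with an epimorphism $\pi\colon G\to E$ and a lift of $t$, again called $t$, such that $G$ contains a lamp. Here a \emph{lamp} is an element $b$ whose conjugates $b^{t^i}$ commute pairwise and for which $\pi(b)$ is a polynomial in $\Z[t]$ with leading and constant coefficient $\pm1$. The \emph{degree} of $b$ is the degree of this polynomial.
\end{definition}

If $b$ is a lamp, then so is $b^{\phi_n}$. Hence every open subgroup of $G$ contains a lamp. We write $\theta\colon G\to\Z_p$ for the map induced by $E\to\gen t$, and $G[q]=\theta^{-1}(q\Z_p)$ for $p$-powers $q$.

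An \emph{extension} of $G$ is an epimorphism $G'\to G$ of finitely generated pro-$p$ groups. We keep the same symbols for homomorphisms defined on $G$ and their composites with $G'\to G$, and for open subgroups of $G$ and their preimages in $G'$. The extension is \emph{$\delta$-thin} if
\[
 \ell_n(G')\le\ell_n(G)+\delta Q^r\qquad\text{for all }n.
\]
Let $\alpha\colon G\to A$ be a finite quotient, and put
\[
 N_A=\ker\pi\cap\ker\alpha.
\]
We say that $G'\to G$ is \emph{defined over $A$} if it is pulled back from an extension of $G/N_A$ and $G'$ is again marked. In this case $N_A$ lifts canonically to a normal subgroup of $G'$, with which we identify it.

All our extensions arise as follows. Let $U\le G$ be open, let $Z$ be a finitely generated normal subgroup of a pro-$p$ group $Y$, and let $\bar\lambda\colon U\to Y/Z$ be a homomorphism. A transversal for $\Omega=U\backslash G$ containing $1$ gives a monomial representation $G\to(Y/Z)\wr\Sym(\Omega)$. The \emph{induced extension} $G'$ is the fibre product of $G$ and $Y\wr\Sym(\Omega)$ over this group. Its kernel is $Z^\Omega$. The \emph{base coordinate}, at the coset $U$, gives a lift $\lambda\colon U\to Y$ of $\bar\lambda$, defined on the preimage of $U$. If $h\in G'$ acts trivially on $\Omega$, then its coordinate at $Ug$ is conjugate in $Y$ to $\lambda(h^{g^{-1}})$.

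\begin{definition}
A \emph{model} is a pro-$p$ group $Y$ with a finite elementary abelian normal subgroup $M$ and compatible decompositions
\[
 Y/M=A\times J\times\gen\vartheta,\qquad Y/M_0=A\times J\times\bigl(M/M_0\rtimes\gen\vartheta\bigr),
\]
where $A$ and $J=\gen{\tau_1}\times\gen{\tau_2}$ are finite, $\gen\vartheta\cong\Z_p$ and $M_0=[M,J]$. We allow $\tau_2=1$.
\end{definition}

Let $v_0,\dots,v_{d-1}$, with $d\ge1$, generate the $\gen\vartheta$-module $M/M_0$, and let $q\ge32d$ be a power of $p$. The base group of $E$ is a free $\Z_p[\![\gen{t^q}]\!]$-module with basis $e_i=t^i$, for $0\le i<q$. Thus there is a homomorphism $E[q]\to J\times(M/M_0\rtimes\gen\vartheta)$ with
\[
 t^q\mapsto\vartheta,\qquad e_0\mapsto\tau_1,\qquad e_d\mapsto\tau_2,\qquad e_{\lceil q/4\rceil+i}\mapsto v_i\quad(0\le i<d),
\]
which kills the remaining $e_i$. Together with a homomorphism $\gamma\colon G[q]\to A$ it gives $\bar\lambda\colon G[q]\to Y/M_0$. We call the induced extension the \emph{extension attached to $(Y,q,\gamma)$}. Its kernel is finite, so it is a marked group. If $\gamma$ is the restriction of a finite quotient map $\alpha\colon G\to A$, it is defined over $A$.

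\begin{lemma}\label{lem:hide}
Suppose that $\gamma$ kills all conjugates $b^{t^i}$ of a lamp $b$ of degree at most $q/32$. Then the image of $G[q]$ in $Y/M$ contains $J$. Moreover, the kernel $V$ of the extension $G'$ attached to $(Y,q,\gamma)$ lies in $S_n(G')$ whenever $Q^p\le q/32$.
\end{lemma}

\begin{proof}
The images of $b$ and $b^{t^d}$ in $Y/M$ generate $J$. This proves the first assertion.

By Nakayama's lemma, it suffices to show that $V\cap S_n(G')$ maps onto $V/[V,G']$. Summing coordinates identifies this group with $C=M_0/[M_0,G[q]]$. Lifts $\tilde v_i$ of the $v_i$ generate $M$ under the commuting actions of $J$ and $t^q$. So $C$ is spanned by the classes
\[
 z_{\lceil q/4\rceil+i}=[\tau_1,\tilde v_i],\qquad z_{\lceil q/4\rceil+i-d}=[\tau_2,\tilde v_i]\qquad(0\le i<d).
\]
The indices $\Delta$ of these elements are distinct and lie in $[7q/32,9q/32]$.

Modulo $[M_0,G[q]]$, the preimage of $J$ in $Y$ is a central extension of the abelian group $J\times M/M_0$ by $C$, so its commutator map is bilinear. Let $u,v\in\ker\theta$ commute, and let $u_j,v_j$, for $j\in\Z/q\Z$, be the coefficients of $\pi(u),\pi(v)$ modulo $t^q-1$. Then the commutator of any lifts of $u$ and $v$ to $G'$ has image
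\[
 \kappa_d\,z+\sum_\Delta\kappa_\Delta z_\Delta\in C,\qquad\text{where}\quad\kappa_s=\sum_j(u_jv_{j+s}-v_ju_{j+s})
\]
and $z$ is the class of the commutator of lifts of $\tau_1$ and $\tau_2$.

Take $u=b^{\phi_n}$, a lamp of degree $l\le q/16$, and put $c_s=\sum_ju_ju_{j+s}$. Then $c_l=\pm1$, and $c_s=0$ unless $s$ is congruent modulo $q$ to an element of $[-l,l]$. Fix one index $\Delta_0$ and take $v=u^{t^i}$ with $i=\Delta_0-l\in[5q/32,9q/32]$. Now $\kappa_s=c_{s-i}-c_{s+i}$. Therefore $\kappa_d=0$, $\kappa_{\Delta_0}=\pm1$, and $\kappa_\Delta=0$ for $\Delta>\Delta_0$. By \eqref{eq:basic}, both $u$ and $v$ have lifts in $S_n(G')$. As $\Delta_0$ varies, their commutators span $C$.
\end{proof}

The next lemma supplies models.

\begin{lemma}\label{lem:rees}
Let $V$ be an elementary abelian normal subgroup of a pro-$p$ group $X$ with $X/V=A\times\Theta$, where $A$ is finite and $\Theta$ is procyclic. Let $\gen\tau$ be a cyclic $p$-group of order at least $m=p|A|$. There is a group $\hat X=\hat V(X\times\gen\tau)$, with $\hat V$ elementary abelian and normal and $\hat V\cap(X\times\gen\tau)=V$, such that
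\begin{enumerate}
\item $\hat X/[\hat V,\tau]=A\times\gen\tau\times(\hat V/[\hat V,\tau]\rtimes\Theta)$, where $X$ maps onto $A\times\Theta$;
\item there is a retraction $\pr\colon\hat VX\to X$ with $\pr(\hat V)=V$;
\item $\tau^m$ centralises $\hat V$, and the $X$-module $\hat V$ embeds in $V^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The augmentation ideal $I$ of $\F_pA$ satisfies $I^{|A|}=0$. Consider
\[
 \hat V=V\oplus\bigoplus_{i\ge0}VI^i\varepsilon^{-i-1}\ \subseteq\ V\otimes\bigl(\F_p[\varepsilon^{\pm1}]/\varepsilon\F_p[\varepsilon]\bigr),
\]
with $\tau$ acting as $1+\varepsilon$. Let $\hat X$ be the push-out of the extension $X\times\gen\tau$ along $V\to\hat V$. We have $V+\hat VI\subseteq\hat V\varepsilon=[\hat V,\tau]$, which gives (1). The displayed decomposition is $X$-invariant, and $\hat V\varepsilon^{|A|+1}=0$. This gives (2) and (3).
\end{proof}

\section{Lifting subgroups}\label{sec:relation}

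We fix some constants that depend only on $p$. Put $n_0=16r+17$ and $s_0=2n_0+1$, and choose $s_1\ge12$ with $p^{s_1-3}\ge s_1+s_0$. The rank of a finite $p$-group is bounded in terms of the largest rank of its abelian subgroups; see \cite{Ol78}. Hence there is $s_2$ such that
\begin{equation}\label{eq:rank}
 \text{every finite $p$-group of rank at least $s_2-2$ contains a copy of $\F_p^{\,s_1}$.}
\end{equation}

\begin{definition}
For subgroups $D,\Sigma$ of a finite $p$-group $A$, let $d(D\mid\Sigma)$ be the largest $s$ for which some epimorphism $D\to\F_p^{\,s}$ kills $D\cap\Sigma^g$ for all $g\in A$. Suppose that $H$ and $\Sigma$ are subgroups of groups mapping onto $A$, with images $\bar H$ and $\bar\Sigma$. We call $H$ \emph{far from $\Sigma$ in $A$} if $d(D\mid\bar\Sigma)\ge6$ for some $D\le\bar H$.
\end{definition}

Being far persists when we pass to a larger finite quotient or to a smaller $\Sigma$.

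\begin{lemma}\label{lem:relation}
Let $\Sigma\le A$ be finite $p$-groups. Let $F=\Sigma\amalg F_0\to A$ be an epimorphism extending the inclusion, with $F_0$ free of finite rank and with kernel $R$. Put $X=F/\Phi(R)$ and $V=R/\Phi(R)$. Suppose that the image $D$ in $A$ of a subgroup $\tilde D\le X$ satisfies $d(D\mid\Sigma)\ge3$, and put $W=\tilde D\cap V$. Then $\dim W\ge|D|$. If $\Sigma=1$, then also
\[
 \dim W(g-1)\ge|D|/\exp(D)\qquad\text{for all }g\in A\smallsetminus\{1\}.
\]
\end{lemma}

\begin{proof}
Let $\chi\colon D\to\F_p^{\,3}$ witness the hypothesis. By the Kurosh theorem for open subgroups \cite[Thm.~9.1.9]{RiZa10}, the preimage $F_D$ of $D$ in $F$ is the free product of a free pro-$p$ group and of subgroups of conjugates of $\Sigma$. So there is a derivation $\partial\colon F_D\to(\F_pD)^3$ whose augmentation is $\chi$. It factors through $F_D/\Phi(R)$ and is $D$-equivariant on $V$. By Nakayama's lemma, $\partial(\tilde D)$ generates the module $(\F_pD)^3$. The induced derivation $D\to(\F_pD)^3/\partial(W)$ takes at most $|D|$ values, and the span of the values of a derivation is a submodule. Thus $\partial(W)$ has codimension at most $|D|$. This proves the first claim. For $1\ne g\in D$ it also gives
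\[
 \dim W(g-1)\ge\tfrac32|D|-|D|\ge|D|/\exp(D).
\]

Now suppose that $\Sigma=1$ and $g\notin D$. The group $D^*=\gen{D,g}$ is not cyclic, so there is $a\in D\smallsetminus\Phi(D^*)$. Lift $a$ to $\tilde D$, and then to an element $h$ of the free group $F_{D^*}$. As $h$ belongs to a basis, there is a derivation $\partial\colon F_{D^*}\to\F_pD^*$ with $\partial(h)=1$. It maps $h^{|\gen a|}$ to the sum $\sigma$ of the elements of $\gen a$. Hence $\partial(W)$ contains $\sigma\F_pD$. This space has dimension $|D:\gen a|$, and $g-1$ is injective on it because $D\cap Dg=\varnothing$.
\end{proof}

Our first application of Lemma~\ref{lem:hide} replaces one subgroup by two lifts in such a way that a large subgroup can stay close to at most one of them.

\begin{proposition}\label{pro:split}
Let $G$ be a marked group with a finite quotient $\alpha\colon G\to A$, let $\Sigma\le\ker\pi$ and let $\delta>0$. There are a $\delta$-thin extension $G'\to G$, defined over $A$ and with finite kernel, subgroups $\Sigma^0,\Sigma^1\le G'$ mapping onto $\Sigma$, and a finite quotient $A^*$ of $G'/N_A$ with the following property. If $H\le G'$ and $\alpha(H)$ has rank at least $s_2$, then $H$ is far from $\Sigma^0$ or from $\Sigma^1$ in $A^*$.
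\end{proposition}

\begin{proof}
Let $I$ be the augmentation ideal of $\F_pA$. The group $X=A\ltimes I$ acts on $\F_pA$ by affine maps that preserve the augmentation. The stabilisers $A^0$ of $0$ and $A^1$ of $1$ are complements to $I$. A vector fixed by a non-trivial element of $A$ has augmentation zero. Hence all fixed points of a non-trivial element of $X$ have the same augmentation.

Apply Lemma~\ref{lem:rees} with $\Theta=1$, and let $G'$ be attached to $(\hat X\times\gen\vartheta,q,\alpha)$. Its kernel has order $p^{O(q)}$. By Lemma~\ref{lem:hide}, the extension is $\delta$-thin for large $q$. Define $\Sigma^i$ by lifting each coordinate of each element of $\Sigma$ to $A^i$. Let $A^*$ be the image of $G'$ in $\hat X\wr\Sym(q)$.

The elements of $H\cap G[q]$ whose base coordinate has trivial $\tau$-component form a subgroup $H_1$. The base coordinate followed by $\pr$ gives $\varphi\colon H_1\to X$, which factors through the image of $H_1$ in $A^*$. An element that is conjugate into $\Sigma^i$ in $A^*$ is mapped by $\varphi$ into a conjugate of $A^i$.

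The group $H_1$ is obtained from $H$ by passing twice to the kernel of a map to a cyclic group. So $\varphi(H_1)$ has rank at least $s_2-2$. By \eqref{eq:rank} it has a subgroup $Z\cong\F_p^{\,6}$ with $Z\le I$ or $Z\cap I=1$. In the second case $Z$ has a fixed point, because $H^1(Z,\F_pA)=0$. In both cases there is $i\in\{0,1\}$ such that $Z$ meets every conjugate of $A^i$ trivially. The image of $\varphi^{-1}(Z)$ in $A^*$ shows that $H$ is far from $\Sigma^i$.
\end{proof}

\section{Forcing congruence subgroups}\label{sec:forcing}

Let $\F$ be a finite field of characteristic $p$, let $k\ge2$, and let $\m$ be the maximal ideal of
\[
 \mathcal O=\F[\![x_1,\dots,x_r,y]\!]/(y^k).
\]
Put $\Pi_i=\ker(\mathrm{SL}_3(\mathcal O)\to\mathrm{SL}_3(\mathcal O/\m^i))$ and $\Pi=\Pi_1$. The associated graded Lie algebra $L=\bigoplus_{i\ge1}L_i$ has components $L_i=\Pi_i/\Pi_{i+1}=\mathfrak{sl}_3\otimes\m^i/\m^{i+1}$, and it is defined over $\F_p$. As $\mathfrak{sl}_3$ is perfect in every characteristic, $L_1$ generates $L$ and $[\Pi_i,\Pi_j]=\Pi_{i+j}$. Furthermore $\Pi_i^{\,p}\le\Pi_{pi}$. We write $\Pi=\Pi^y\rtimes\Pi^x$, where $\Pi^y$ is the kernel of the substitution $y\mapsto0$ and $\Pi^x$ consists of the matrices that do not involve $y$. Accordingly $L_1=L^x\oplus L^y$, with summands of dimensions $8r$ and $8$ over $\F$.

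\begin{definition}
A \emph{carrier of type $k$} in a marked group $G$ is a normal subgroup $K\le\ker\pi$, together with a homomorphism $\rho\colon G\to\Pi\wr\Sym(\Omega)$ that maps $K$ isomorphically onto $\Pi_2^{\,\Omega}$, for some $\F$ and some finite non-empty set $\Omega$. For $i\ge2$, we denote by $K_i\le K$ the subgroup corresponding to $\Pi_i^{\,\Omega}$.
\end{definition}

Note that $\log|K:K_i|$ is asymptotic to a positive multiple of $i^r$. The groups $K_i$ are finitely generated, so the subgroups of bounded index in any one of them contain a common $K_{i'}$.

\begin{lemma}\label{lem:lower}
For every carrier there is $c_0\in(0,1]$, depending only on $\rho(G)$, such that $\rho(S_n(G))\le\Pi_i^{\,\Omega}$ whenever $1\le i\le c_0Q$. Consequently there is $c\in(0,1]$ with
\[
 \ell_n(G/K_m)\ge c\min(Q,m)^r\qquad\text{for all }Q,m\ge1/c.
\]
\end{lemma}

\begin{proof}
Let $p^a$ be the index of $U=\rho^{-1}(\Pi^\Omega)$ in $G$. For $\mathcal P^*$ and $\mathcal F$ we have $S_{n+a}(G)\le S_n(U)$. The $p^a$th power of the augmentation ideal of $\F_p[\![G]\!]$ lies in the ideal generated by the augmentation ideal of $U$, and so $D_{p^an}(G)\le D_n(U)$. For these three series $S_n(\Pi)\le\Pi_Q$, so we may take $c_0=p^{-a}$. The terms of $\mathcal P$ and $\mathcal L$ lie in those of $\mathcal P^*$ and $\mathcal D$ respectively.
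\end{proof}

\begin{definition}
Let $\alpha\colon G\to A$ be a finite quotient of a marked group, and let $\Sigma\le G$. A subgroup $D\le\ker\theta$ is \emph{active for $(A,\Sigma)$} if $d(\alpha(D)\mid\alpha(\Sigma))\ge5$ and
\begin{equation}\label{eq:active}
 |\alpha(D)|/\exp(\alpha(D))^3\ \ge\ d(D\cap N_A)+d(\pi(D))+s_0.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:force}
Let $G$ be a marked group with a finite quotient $\alpha\colon G\to A$. Let $\Sigma\le\ker\pi$, $k\ge2$ and $\delta>0$. There are a $\delta$-thin extension $G'\to G$ defined over $A$, a carrier $(K,\rho)$ of type $k$ that is open in its kernel and has $\rho(N_A)=1$, and an integer $j$, such that the following hold.
\begin{enumerate}
\item If the image of $H\le G'$ in $G$ contains a subgroup that is active for $(A,\Sigma)$, then $K_j\le H$. The same holds, with the same $j$, for the extension $G'/N\to G/N$, whenever $N\le N_A$ is normal in $G$.
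\item Some $\Sigma'\le G'$ maps onto $\Sigma$ and satisfies $\rho(\Sigma')\le\Pi^x\wr\Sym(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct extensions $G'\to G_2\to G_1\to G$. The two lower ones have finite abelian kernels. They serve to prevent $H$ from lying diagonally across different coordinates of the carrier.

\smallskip
\noindent\textsl{Step 1: the first abelian layer.}
Choose $F=\alpha(\Sigma)\amalg F_0\to A$ as in Lemma~\ref{lem:relation}, and let $X_0=F/\Phi(R)$. Let $R'$ be the kernel of $F\amalg\gen\vartheta\to A\times\gen\vartheta$. Put $X=(F\amalg\gen\vartheta)/\Phi(R')$ and $V=R'/\Phi(R')$. The preimage of $\gen\vartheta$ in $F\amalg\gen\vartheta$ is free of finite rank, by the Kurosh theorem. Hence $V$ is a free $\F_p[\![T]\!]$-module of finite rank, where $T=\vartheta-1$. So is the module $\hat V$ given by Lemma~\ref{lem:rees}; let $d_1$ be its rank.

For each $p$-power $u$, the group $Y_1=\hat X/\hat VT^u$ is a model with $J=\gen\tau$, and its module $M_1=\hat V/\hat VT^u$ is free over $\F_p[T]/(T^u)$. The map $\pr$, followed by $\vartheta\mapsto1$, sends the kernel of $Y_1\to\gen\tau$ to $X_0$ and kills $M_1T$.

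Let $G_1$ be attached to $(Y_1,q_1,\alpha)$, with kernel $V_1$ and base coordinate $\lambda_1$. For large $q_1$ we have $\alpha(t^{q_1})=1$, and so $V_1$ is generated by $d_1$ elements as an $\F_p[t]$-module. By \eqref{eq:basic}, $\ell_n(G_1)-\ell_n(G)\le d_1Q^p$. By Lemma~\ref{lem:hide}, this difference vanishes for $Q^p\le q_1/32$. We can therefore fix $q_1$ such that $G_1\to G$ is $\delta/2$-thin for every $u$.

Let $U_1$ be the normal core in $G$ of the kernel of $G[q_1]\to A\times\gen\tau$, and put $e=|G:U_1|$. Neither depends on $u$. Fix a lamp of $G$ in $U_1$. Any lift of it to $G_1$ is a lamp, because the coordinates of its conjugates lie in the abelian group $M_1$.

From now on $q$ is a large power of $p$ and $u=qe/q_1$. All implied constants are independent of $q$. The map $\lambda_1$ induces a homomorphism
\[
 U_1\cap G_1[qe]\longrightarrow M_1\times\gen{\vartheta^u}/\gen{\vartheta^{pu}},
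\]
whose kernel is normal in $G_1[q_1]$. Let $\Lambda_0$ be the quotient of $U_1\cap G_1[qe]$ by the normal core of this kernel in $G_1$. It is an $\F_pG_1$-module of dimension $O(q)$.

\smallskip
\noindent\textsl{Step 2: the second abelian layer.}
Let $\gamma$ be the quotient map from $G[q]$ onto $\Gamma=G[q]/(U_1\cap G[qe])$, a group of order at most $e^2$. Put $m=p|\Gamma|$ and $h=\lfloor q^{2/3}\rfloor$. Let $J=\gen{\tau_1}\times\gen{\tau_2}$, with both factors of order $pm$. For $i\in\{1,2\}$ put $\Gamma_i=\Gamma\times\gen{\tau_{3-i}}$. Let $X_i$ be the group $F/\Phi(R)$ of Lemma~\ref{lem:relation} for a minimal free presentation of $\Gamma_i$, and let $X_i'=(\F_p\Gamma_i)^h\rtimes\Gamma_i$. Apply Lemma~\ref{lem:rees} to $X_i$ and to $X_i'$, with $\Theta=\gen{\tau_{3-i}}$ and $\tau=\tau_i$.

Let $Y_2$ be the direct product of $\gen\vartheta$ with the fibre product of $\hat X_1,\hat X_2,\hat X_1',\hat X_2'$ over $\Gamma\times J$. This is a model. Its module is $\Lambda_1\oplus\Lambda_2$, where $\Lambda_1$ comes from $\hat X_1,\hat X_2$ and $\Lambda_2$ comes from $\hat X_1',\hat X_2'$, and has dimension $O(h)$. For large $q$ we may form the extension $G_2$ of $G_1$ attached to $(Y_2,q,\gamma)$, with kernel $V_2$ and base coordinate $\lambda_2$. Using the lamp fixed in Step~1, Lemma~\ref{lem:hide} gives
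\begin{equation}\label{eq:V2}
 V_2\le S_n(G_2)\quad\text{for }Q^p\le q/32;\qquad\text{also}\quad\log|V_2|=O(q^2).
\end{equation}
This extension is pulled back from $G$. Hence the kernel of $G_2\to G$ is the elementary abelian group $V_1\times V_2$.

Let $U$ be the kernel of the epimorphism $G[q]\to\Gamma\times J$, and put $\Omega=U\backslash G$. Then $|\Omega|=O(q)$. On the preimage of $U$ in $G_2$, the quotient map to $\Lambda_0$ and the map $\lambda_2$ define a homomorphism
\[
 \psi\colon U\longrightarrow\Lambda_0\oplus\Lambda_1\oplus\Lambda_2.
\]

\smallskip
\noindent\textsl{Step 3: separating coordinates.}
Suppose that the image of $H\le G_2$ in $G$ contains an active subgroup $D$, and put $Z=H\cap(V_1\times V_2)$. We claim that
\begin{enumerate}
\item[(i)] the image of $Z$ in $\Lambda_0$ has dimension at least $s_0$;
\item[(ii)] for $g\in G_2\smallsetminus U$ and $(a,a')\in\F_p^{\,2}\smallsetminus\{0\}$, the linear map $z\mapsto a\psi(z)+a'\psi(z^g)$ has rank at least $s_0$ on $Z$.
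\end{enumerate}
We may assume that $H$ maps onto $D$. Put $\mu=d(D\cap N_A)+d(\pi(D))$. For $\nu\in\{1,2\}$, let $H_\nu\le H$ be the kernel of the $J$-component of $\lambda_\nu$, so that $H/H_\nu$ is abelian and $2$-generated. Let $D_1$ be the image of $H_1$ in $A$, and $D_2$ the image of $H_2$ in $\Gamma$. The ratio of order to exponent does not increase on passing to a quotient. Therefore
\[
 d(D_1\mid\alpha(\Sigma))\ge3,\qquad d(D_2)\ge3,\qquad|D_\nu|/\exp(D_\nu)\ge\mu+s_0.
\]
The retractions give homomorphisms $H_1\to X_0$ and $H_2\to X_i$, for $i\in\{1,2\}$. Apply Lemma~\ref{lem:relation} to their images. In each case $W$ is the image of $\ker(H_\nu\to D_\nu)$. This kernel contains $Z$, and its quotient by $Z$ is a group between $D\cap N_A$ and $D\cap\ker\alpha$. As $\pi(D)$ is abelian, the quotient is generated by $\mu$ elements. So the image of $Z$ has codimension at most $\mu$ in $W$. We conclude that
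\begin{enumerate}
\item[(iii)] the image of $Z$ in $M_1/M_1T$ has dimension at least $s_0$;
\item[(iv)] for $1\ne g\in\Gamma_i$, the operator $g-1$ has rank at least $s_0$ on the image of $Z$ in $X_i$.
\end{enumerate}

Clearly (iii) implies (i). To prove (ii), project to the $G_2$-module $\Lambda_0$ if $g\notin G[q]$, and to the $G[q]$-module $\Lambda_1$ otherwise. As $g$ acts unipotently, $a+a'g$ is either invertible or a non-zero multiple of $g-1$. It is thus enough to find a power $g'$ of $g$ such that $g'-1$ has rank at least $s_0$ on the image of $Z$.

If $g\notin G[q]$, take $g'=g^e\in U_1\smallsetminus G[qe]$. It acts on $M_1$ as $\vartheta^s$ with $s\not\equiv0\pmod u$. Its fixed vectors lie in $M_1T$, and (iii) applies. If $g\in G[q]\smallsetminus U$, take a power $g'$ whose image in $\Gamma\times J$ has order $p$. Its image in $\Gamma_i$ is non-trivial for some $i$. Its $\tau_i$-component is a power of $\tau_i^{\,m}$, which centralises the module of $\hat X_i$. So (iv) applies, and the claim is proved.

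\smallskip
\noindent\textsl{Step 4: a generic linear map.}
The element $t^{qe}$ lies in $U$ and has non-zero image in $\Lambda_0$. Let $\Lambda$ be the quotient of $\Lambda_0\oplus\Lambda_1\oplus\Lambda_2$ by the span of $\psi(t^{qe})$, and put $\Lambda'=\Lambda/\Lambda_1$. We now regard $\psi$ as a map to $\Lambda$. The ranks in (i) and (ii) remain at least $2n_0$, where (i) is read in $\Lambda'$. For $i\in\{1,2\}$ and $1\le l\le h$, let $w_{i,l}\in\Lambda_2$ be the sum of the elements of $\Gamma_i$ in the $l$th summand of $(\F_p\Gamma_i)^h$. These $2h$ vectors are independent in $\Lambda'$.

Choose a prime $f=O(q)$ with $f\ge q+4n_0\dim\Lambda$, and let $\F$ have $p^f$ elements. For large $q$ there is an $\F_p$-linear map $\xi\colon\Lambda\to L_1$, whose $L^y$-component factors through $\Lambda'$, with the following properties.
\begin{enumerate}
\item[(G1)] If $v_1,\dots,v_{n_0}\in\Lambda$ are independent in $\Lambda'$, then the $\xi(v_l)$ span $L_1$ over $\F$.
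\item[(G2)] Let $v_l,v_l'\in\Lambda$ for $1\le l\le n_0$, and let $\sigma\in\mathrm{Gal}(\F/\F_p)$. Suppose that all $2n_0$ vectors are independent, or that $\sigma\ne1$ and the vectors $v_l=v_l'$ are independent. Then the $\F$-span of the pairs $(\xi(v_l),\xi(v_l')^\sigma)$ contains $L^x\oplus L^x$.
\item[(G3)] The brackets $[\xi(w_{1,l}),\xi(w_{2,l'})]$ span $L_2$ over $\F_p$.
\end{enumerate}

To see this, choose both components of $\xi$ uniformly and independently at random. A given instance of (G1) fails with probability at most $|\F|^{8r+8-n_0}\le p^{-f}$.

If an instance of (G2) fails, then the $n_0$ pairs are killed by an $\F$-linear form on $L_1\oplus L_1$ that is non-zero on $L^x\oplus L^x$. Since $f$ is prime, an additive map $z\mapsto az+a'z^\sigma$ of $\F$ with $\sigma\ne1$ and $(a,a')\ne0$ has a kernel of order at most $p$. So in both cases of (G2), conditionally on the $L^y$-component, a given form kills all the pairs with probability at most $(p/|\F|)^{n_0}$. There are at most $|\F|^{n_0-1}$ forms. Hence the instance fails with probability at most $p^{n_0-f}$. The total number of instances of (G1) and (G2) is at most $2fp^{f/2}$, so both hold with probability tending to $1$.

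For (G3), each of the $p^{O(q)}$ non-zero $\F_p$-linear forms on $L_2$ is the trace of an $\F$-linear form. Composed with the bracket, it therefore gives a bilinear form on $L_1$ of rank at least $f$. The probability that the $\xi(w_{1,l})$ span fewer than $h/2$ dimensions modulo the radical is at most $2^hp^{(h-f)h/2}$. If they span at least $h/2$ dimensions, then they are orthogonal to all $\xi(w_{2,l'})$ with probability at most $p^{-h^2/2}$. As $h^2/q\to\infty$ and $h/f\to0$, property (G3) also holds with probability tending to $1$.

\smallskip
\noindent\textsl{Step 5: the carrier, and the proof of \textup{(2)}.}
Let $G'$ be the extension of $G_2$ induced by $\xi\psi\colon U\to\Pi/\Pi_2$. Its kernel $K=\Pi_2^{\,\Omega}$ is a carrier. The whole construction is pulled back from $G/N_A$. A small open normal subgroup of $G$ lifts to a normal subgroup of $G_2$, and then of $G'$. Hence $G'$ is marked, and the extension is defined over $A$.

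Lift $\Sigma$ to $\Sigma_1\le G_1$ by lifting each coordinate into a suitable conjugate of the free factor $\alpha(\Sigma)$. Elements of $\Sigma_1\cap U_1$ have trivial coordinates. Let $\Sigma_2\le G_2$ consist of those lifts of elements of $\Sigma_1$ whose coordinates have their $\hat X_1'$- and $\hat X_2'$-components in the complement $\Gamma$. Then $\Sigma_2$ maps onto $\Sigma$, and $\psi(U\cap\Sigma_2^{\,g})\subseteq\Lambda_1$ for all $g\in G_2$. Thus $\xi\psi(U\cap\Sigma_2^{\,g})\subseteq L^x$. Choose the transversal for $\Omega$ so that the representatives of each $\Sigma_2$-orbit lie in one coset $g\Sigma_2$. The monomial representation then maps $\Sigma_2$ into $L^x\wr\Sym(\Omega)$. We take for $\Sigma'$ the group of all lifts of elements of $\Sigma_2$ with entries in $\Pi^x$.

\smallskip
\noindent\textsl{Step 6: the proof of \textup{(1)}.}
Form $Z$ as in Step~3 for the image of $H$ in $G_2$. The coordinate of $z\in Z$ at $\omega=Ug$ is $\xi\psi_\omega(z)\in L_1$, where $\psi_\omega(z)=\psi(z^{g^{-1}})$. Conjugates of active subgroups are active, so Step~3 applies to all conjugates of $H$.

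Let $\omega\ne\omega'$. We claim that there are $z_1,\dots,z_{n_0}\in Z$ such that the $2n_0$ vectors $\psi_\omega(z_l),\psi_{\omega'}(z_l)$ are independent. Suppose that fewer than $n_0$ elements have been chosen. Modulo the span of their images, each of the $p+1$ essentially different maps $a\psi_\omega+a'\psi_{\omega'}$ still has rank at least $2$, by (ii). As $p+1<p^2$, their kernels do not cover $Z$, and we can choose a further element.

Now identify $\F\otimes_{\F_p}L^\Omega$ with a direct sum of copies of $L$, indexed by the pairs $\iota=(\omega,\sigma)\in\Omega\times\mathrm{Gal}(\F/\F_p)$. Let $\mathfrak h$ be the graded $\F$-subalgebra generated by the image of $Z$. By (i) and (G1), it projects onto each summand. For $\iota'\ne\iota$, the elements of $\mathfrak h$ that vanish at $\iota'$ therefore project to an ideal of the summand at $\iota$. By (G2) this ideal contains $L^x$, hence it contains $\mathfrak{sl}_3\otimes\mathfrak x$, where $\mathfrak x=(x_1,\dots,x_r)$. Taking an iterated bracket over all $\iota'\ne\iota$, we find that $\mathfrak h$ contains $\mathfrak{sl}_3\otimes\mathfrak x^{|\Omega|f}$ in the summand at $\iota$. So $\mathfrak h$ contains all homogeneous elements of degree at least $j=|\Omega|f+k$. By comparing dimensions, the same is true of the $\F_p$-subalgebra of $L^\Omega$ generated by the image of $Z$.

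Let $\tilde Z$ be the preimage of $Z$ in $H$. As $Z$ is abelian, $[\tilde Z,\tilde Z]\le K$. We have just shown that commutators of weight $i$ in $\tilde Z$ generate $K_i$ modulo $K_{i+1}$, for every $i\ge j$. Thus $K_j\le H$. All maps used in Steps~3 and~6 kill $N_A$, so the argument applies unchanged to $G'/N\to G/N$.

\smallskip
\noindent\textsl{Step 7: thinness.}
We first show that $K\le S_n(G')$ whenever $Q^p\le q/32$. By (G1), $\xi\psi(U)$ spans $L_1$ over $\F$. Therefore $K_3\le[K,G']$, and summing coordinates identifies $K/[K,G']$ with $L_2$.

Consider two elements $v,v'\in V_2$ supported at the base coordinate: $v$ is the generator $1$ of the $l$th summand of $(\F_p\Gamma_1)^h$, and $v'$ is the sum of the elements of $\Gamma$ in the $l'$th summand of $(\F_p\Gamma_2)^h$. They do belong to $V_2$, by Lemma~\ref{lem:rees}(1). The first is fixed by $\tau_1$, and the second by $\Gamma\times\gen{\tau_2}$. So the commutator of lifts of $v$ and $v'$ has image
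\[
 \sum_{g\in\Gamma\times J}[\xi(vg),\xi(v'g)]=[\xi(w_{1,l}),\xi(w_{2,l'})]\in L_2.
\]
By \eqref{eq:V2} the lifts can be chosen in $S_n(G')$. Now (G3) yields $K=(K\cap S_n(G'))[K,G']$, and hence $K\le S_n(G')$. So $\ell_n(G')=\ell_n(G_1)$ in this range.

Next suppose that $Q^p>q/32$. We claim that
\begin{equation}\label{eq:depth}
 K_i\le S_n(G')\qquad\text{for some }i=O(Qq^{-1/p}).
\end{equation}
Let $n_1$ be maximal with $Q(n_1)^p\le q/32$, so that $K\le S_{n_1}(G')$. Taking commutators gives $K_{2a}\le S_{an_1}(G')$ for $\mathcal D$ and $\mathcal L$, and $K_{2^{a+1}}\le S_{n_1+a}(G')$ for $\mathcal F$. This proves \eqref{eq:depth} for these three series.

For the other two it suffices to treat $\mathcal P$ with $Q=qea$, where $a\ge1$ is a $p$-power. The $t$-orbit of the base point of $\Omega$ has length $qe$, and the base coordinate of $t^{qe}$ lies in $\Pi_2$, by the definition of $\Lambda$. As $v$ runs through the base factor $\Pi_2$ of $K$, the base coordinate of $(vt)^{qe}$ therefore runs through all of $\Pi_2$. Hence $S_n(G')$ contains $[g^a,\Pi_2]$, inside the base factor, for all $g\in\Pi_2$. Take for $g$ the diagonal matrices with entries $1+x_l^2$, $1$ and $(1+x_l^2)^{-1}$ in any order. We obtain all elementary matrices with off-diagonal entry in
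\[
 \m^2(x_1^{2a},\dots,x_r^{2a})\supseteq\m^s,\qquad\text{where }s=2ra+k+2.
\]
Together with their commutators with $\Pi_2$, these generate a group containing $\Pi_{s+2}$. By transitivity $K_{s+2}\le S_n(G')$, and \eqref{eq:depth} follows.

Since $|\Omega|f=O(q^2)$ and $r=3p$, we deduce from \eqref{eq:V2} and \eqref{eq:depth} that
\[
 \ell_n(G')-\ell_n(G_1)=O\bigl(q^2(Qq^{-1/p})^r\bigr)=O(Q^r/q).
\]
Thus $G'\to G_1$ is $\delta/2$-thin for large $q$, and the proof is complete.
\end{proof}

\section{The inductive step}\label{sec:step}

We now pass from one carrier to the next. On the way we insert a finite layer that causes a dip of prescribed size for subgroups close to $\Sigma$.

\begin{proposition}\label{pro:step}
Let $G$ be a marked group with a carrier $K$ that is open in $\ker\pi$, let $j\ge2$, and let $\epsilon\in(0,1)$. There is $Q_0$ with the following property. Let $F$ be a finite quotient of $G$, let $\Sigma\le\ker\pi$, $x\in(0,1)$ and $\delta>0$. Then for all sufficiently large $m$ there are
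\begin{itemize}
\item a marked extension $G^+\to G/K_m$, whose kernel contains a carrier $K^+$ that is open in the kernel of $\pi\colon G^+\to E$;
\item an integer $j^+$ and a finite quotient $F^+$ of $G^+$;
\item subgroups $\Sigma^0,\Sigma^1\le G^+$ mapping onto $\Sigma K_m/K_m$,
\end{itemize}
such that the following hold for each standard series and all $H\le G^+$.
\begin{enumerate}
\item The extension is $\delta$-thin, and $\ell_n(G^+)\ge Q^{r-1/2}$ for $Q\ge Q_0$.
\item If the image of $H$ in $F$ has rank at least $s_2$, then $K^+_{j^+}\le H$, and $H$ is far from $\Sigma^0$ or from $\Sigma^1$ in $F^+$.
\item Suppose that the image of $H$ in $G/K_m$ contains $K_j/K_m$, and let $Q\ge Q_0$. Then $\den_n(H)\ge x-\epsilon$. If moreover $H$ is far from $\Sigma$ in $F$, then $\den_n(H)\ge1-\epsilon$.
\item There is an index $n$ with $Q\ge Q_0$, independent of $H$, such that $\den_n(H)\le x+\epsilon$ unless $H$ is far from both $\Sigma^0$ and $\Sigma^1$ in $F^+$.
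\end{enumerate}
\end{proposition}

\begin{proof}
Take $c_0$ and $c$ from Lemma~\ref{lem:lower}, and put $a_0=\log|\ker\pi:K_j|$. Choose $Q_0\ge c^{-2}$ such that $2Q^{p+1}+a_0\le\epsilon cQ^r/8$ for $Q\ge Q_0$. We may assume that $\delta\le\epsilon cc_0^r/8$.

\smallskip
\noindent\textsl{The construction.}
Choose a finite quotient $F'$ of $G$, lying over $F$, whose kernel meets $\ker\pi$ inside $K$. Let $A_a$ be the image of $G$ in $F'\times(\Pi/\Pi_a)\wr\Sym(\Omega)$. For large $a$ we have $N_{A_a}=K_a$. Moreover $\exp(A_a)=O(a)$ and $d(K_a)=O(a^r)$, whereas $|K_i:K_a|$ grows exponentially in $a^r$ for fixed $i$. So we obtain:
\begin{enumerate}
\item[$(*)$] Given $i$, if $a$ is large enough, then every subgroup of $\ker\theta$ of the form $\gen{h_1,\dots,h_5}K_i$ satisfies \eqref{eq:active} for $A_a$.
\end{enumerate}

Choose $i\ge j$ such that $K_i$ has trivial image in $F$, and choose $A=A_a$ with $a\ge i$ according to $(*)$. Let $G_1\to G$ be the $\delta/3$-thin extension given by Proposition~\ref{pro:split} for $A$ and $\Sigma$. Apply Theorem~\ref{thm:force} to $G_1$, $A$ and the preimage of $\Sigma$, with $k\ge4/\epsilon$. This gives a $\delta/3$-thin extension $G_2\to G_1$, a carrier $B$ of type $k$ and a subgroup $\Sigma'$. Let $N_B$ be the kernel of $G_2\to G$; it contains $B$ as an open subgroup.

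Suppose that $H\le G_2$ is far from $\Sigma$ in $F$ and that its image in $G$ contains $K_j$. Passing to $\ker\theta$ costs at most one of the six dimensions in the definition of being far. So this image contains a subgroup $\gen{h_1,\dots,h_5}K_i$ that is active for $(A,\Sigma)$. Apply Theorem~\ref{thm:force}(1) modulo the finite kernel of $G_1\to G$. It shows that $|N_B:H\cap N_B|$ is bounded independently of $H$. Then $|K_a:H\cap K_a|$ is bounded too, and there is $i'\ge a$ with $K_{i'}\le H$ for all such $H$.

By $(*)$ we may choose $A'=A_{a'}$ so that $K_{i'}$ is active for $(A',1)$, both in $G$ and in $G_2$. Choose $\lambda>0$ such that, for $m'=\lceil\lambda m\rceil$, the numbers
\[
 \kappa=\log|K:K_m|\qquad\text{and}\qquad\beta=\log|B:B_{m'}|
\]
satisfy $\kappa/(\kappa+\beta)\to x$ as $m\to\infty$. Let $W$ be the image of $G_2$ in the group $(\Pi/\Pi_{m'})\wr\Sym(\Omega)$ belonging to the carrier $B$. By Lemma~\ref{lem:lower} there is $c_2\ge1$, independent of $m$, such that $S_n(G_2)$ has trivial image in $W$ for $Q\ge c_2m$. Choose $\delta'\le\delta/3$ with
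\begin{equation}\label{eq:delta}
 \delta'(pc_2m)^r\le\epsilon\kappa/4\qquad\text{for all large }m.
\end{equation}
Apply Theorem~\ref{thm:force} to $G_2$, $A'$ and the trivial subgroup. This gives a $\delta'$-thin extension $G_3\to G_2$, with kernel $N_C$ and carrier $K^+$.

None of $G_1,G_2,G_3$ depends on $m$. For large $m$, the groups $K_m$ and $N_B$ are normal subgroups of $G_3$, and we put
\[
 G^+=G_3/(K_m\times B_{m'}).
\]
Intersect $\Sigma'$ with the preimages of the two subgroups provided by Proposition~\ref{pro:split}. Let $\Sigma^0,\Sigma^1$ be the images in $G^+$ of the preimages in $G_3$ of these intersections. Let $F^+$ be any finite quotient of $G^+$ lying over $W$ and over the group $A^*$ of that proposition.

\smallskip
\noindent\textsl{Proof of \textup{(1)} and \textup{(2)}.}
The extension $G_3\to G$ is $\delta$-thin, hence so is $G^+\to G/K_m$. By Lemma~\ref{lem:lower} there is $c'>0$, independent of $m$, such that for large $m$
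\begin{equation}\label{eq:size}
 \ell_n(G^+)\ge c\min(Q,m)^r\ \text{ for }Q\ge Q_0,\qquad\ell_n(G^+)\ge c'Q^r\ \text{ for }Q\ge m.
\end{equation}
This gives (1).

Let $H$ be as in (2). By \eqref{eq:rank}, its image in $G/N_{A'}$ has an $s_1$-generated subgroup, inside $\ker\theta$, whose image in $A'$ is $\F_p^{\,s_1}$. By the choice of $s_1$, this subgroup of $G/N_{A'}$ is active for $(A',1)$. Apply Theorem~\ref{thm:force}(1) modulo the kernel of $G_2\to G/N_{A'}$, which has finite image in $G^+$. It shows that $|K^+:H\cap K^+|$ is bounded independently of $H$, and this provides $j^+$. The rest of (2) is Proposition~\ref{pro:split}.

\smallskip
\noindent\textsl{Proof of \textup{(3)}.}
Let $\tilde H$ be the preimage of $H$ in $G_3$. Its image in $G$ contains $K_j$, and hence the active subgroup $K_{i'}$. By Theorem~\ref{thm:force}(1), applied modulo $N_B$, the index $|\tilde HN_BN_C:\tilde HN_B|$ is bounded. If $H$ is far from $\Sigma$, then the image of $\tilde H$ in $G_2$ contains $K_{i'}$ and a subgroup of bounded index in $N_B$. In this case the theorem shows that even $|\tilde HN_BN_C:\tilde H|$ is bounded. Let $p^{c_1}$ be a common bound; it is independent of $m$ and $H$.

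By thinness, the image of $N_BN_C$ in $G^+/S_n(G^+)$ has order at most $p^{\delta Q^r}$. Let $p^{b_n}$ be the order of the image of $N_B$. We obtain
\[
 \log|G^+:HS_n(G^+)|\le\eta_n+b_n,\quad\text{where}\quad\eta_n=2Q^{p+1}+a_0+\min(c_1,\delta Q^r),
\]
and the term $b_n$ may be omitted if $H$ is far from $\Sigma$. By \eqref{eq:size}, for large $m$ we have $\eta_n\le\epsilon\ell_n(G^+)/4$ for all $Q\ge Q_0$.

It remains to bound $b_n$. If $Q\le m/c_0$, then $b_n\le\delta Q^r\le\epsilon\ell_n(G^+)/8$. If $Q\ge m/c_0$, then $\ell_n(G^+)\ge\kappa+b_n$ by Lemma~\ref{lem:lower}, while $b_n\le\beta+\log|N_B:B|$. For large $m$ this gives $b_n/\ell_n(G^+)\le1-x+\epsilon/2$. Both parts of (3) follow.

\smallskip
\noindent\textsl{Proof of \textup{(4)}.}
Choose $n$ with $c_2m\le Q\le pc_2m$. Then $W$ is a quotient of $G^+/S_n(G^+)$. By \eqref{eq:delta} we have $\ell_n(G^+)\le(1+\epsilon/2)(\kappa+\beta)$ for large $m$.

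Let $W^y\trianglelefteq W$ be the image of $(\Pi^y\cap\Pi_2)^\Omega\le B$. As $B$ has type $k$, we have $\log|W^y|=(1-1/k+o(1))\beta$ for $m\to\infty$. By Theorem~\ref{thm:force}(2), the group $W^y$ meets every conjugate of the images of $\Sigma^0$ and $\Sigma^1$ trivially. So, unless $H$ is far from both, the image of $H$ meets $W^y$ in a group of rank at most $5$. That group has order at most $p^{5m'}$, because $W^y$ has a series of length at most $m'$ with elementary abelian factors. Hence, for large $m$,
\[
 1-\den_n(H)\ge\frac{\log|W^y|-5m'}{(1+\epsilon/2)(\kappa+\beta)}\ge1-x-\epsilon.\qedhere
\]
\end{proof}

\section{Prescribed Hausdorff spectra}\label{sec:spectra}

We use two standard facts from \cite[Sec.~14]{Ke95}. The image of a Polish space under a Borel map to $[0,1]$ is a Suslin set, and every non-empty Suslin set is a continuous image of the Baire space $\N_0^{\,\N}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
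Clearly (c) implies (b). The closed subgroups of a countably based profinite group form a compact metrisable space, on which each function $\den_n$ is continuous. So Hausdorff dimension is a Borel function, and (b) implies (a).

Now assume (a), and choose a continuous surjection $\varphi\colon\N_0^{\,\N}\to X$. Label the finite words $w$ in the letters $0,1$ by
\[
 x(w)=\begin{cases}\varphi(n_1,\dots,n_i,0,0,\dots)&\text{if }w=0^{n_1}1\cdots0^{n_i}1\text{ with }i\ge1,\\ 1&\text{otherwise.}\end{cases}
\]
For an infinite word $\zeta$, let $x(\zeta)$ be the lower limit of the labels of its prefixes. This is $\varphi(n_1,n_2,\dots)$ if $\zeta=0^{n_1}10^{n_2}1\cdots$, and it is $1$ if $\zeta$ has only finitely many ones. So the numbers $x(\zeta)$ fill exactly the set $X$. List the finite words as $w_1,w_2,\dots$ in order of increasing length. Put $\epsilon_k=2^{-k}$, and choose $x_k\in(0,1)$ with $|x_k-x(w_k)|\le\epsilon_k$.

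\smallskip
\noindent\textsl{The group.}
Apply Theorem~\ref{thm:force} to $E$, with $A=1$ and $\delta<2^{-r}$. This gives a marked group $G_1$ with a carrier $K^{(1)}$ open in $\ker\pi$. Thinness for the Frattini series shows that $d(G_1)=2$. Put $j_1=2$ and $\Sigma_{w_1}=\ker\pi$. Choose a finite quotient $F_0^+$ of $G_1$ in which the image of $\ker\pi$ has rank at least $s_2$.

Suppose that $G_k$, $K^{(k)}$, $j_k$ and $F_{k-1}^+$ have been constructed. Choose $Q_k\ge k+1$ larger than the number $Q_0$ of Proposition~\ref{pro:step} for $G_k$, $j_k$ and $\epsilon_k$. For $k>1$, we also require that $Q_k$ exceed $Q_{k-1}$ and the scales of the five indices provided by part (4) in the previous step. Choose a finite quotient $F_k$ of $G_k$ that lies over $F_{k-1}^+$, over $F_{k-1}$ if $k>1$, and over all $G_k/S_n(G_k)$ with $Q\le Q_k$.

Apply the proposition with $F=F_k$, $\Sigma=\Sigma_{w_k}$, $x=x_k$ and $\delta=\delta_k=2^{-k}Q_k^{-r}$. We take $m=m_k\ge Q_k$ so large that $F_k$ is a quotient of $\bar G_k=G_k/K^{(k)}_{m_k}$; the indices in (4) then have scale at least $Q_k$. This gives $G_{k+1}\to\bar G_k$, together with $K^{(k+1)}$, $j_{k+1}$, $F_k^+$ and two subgroups, which we call $\Sigma_{w_k0}$ and $\Sigma_{w_k1}$. We use the same names for their images in $\bar G_{k+1}$ and for the preimages of those in all later groups.

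The map $G_{k+1}\to\bar G_k$ factors through $\bar G_{k+1}$, and we put $G=\varprojlim\bar G_k$. As $\delta_kQ_k^r<1$, thinness and the choice of $m_k$ give
\begin{equation}\label{eq:stable}
 G/S_n(G)=\bar G_k/S_n(\bar G_k)=G_k/S_n(G_k)\qquad\text{for }Q\le Q_k.
\end{equation}
In particular, $G$ is $2$-generated and $G=\varprojlim F_k$. It maps onto $E$, so it is not $p$-adic analytic. Each $\bar G_k$ is an extension of $E$ with finite kernel, and $\ell_n(G)\le\ell_n(\bar G_k)+\sum_{l\ge k}\delta_lQ^r$. Together with Proposition~\ref{pro:step}(1), this shows that
\begin{equation}\label{eq:growth}
 Q^{r-1/2}\le\ell_n(G)\quad\text{for }Q\ge Q_1,\qquad\text{and}\qquad\ell_n(G)=o(Q^r).
\end{equation}

\smallskip
\noindent\textsl{Every dimension lies in $X$.}
Fix a standard series $\mathcal S$, and let $H\le G$. If $H$ has finite rank, then $\log|H:H^{p^n}|=O(n)$. So $\hdim_G^{\mathcal S}(H)=0$, by \eqref{eq:basic} and \eqref{eq:growth}.

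Suppose instead that the image of $H$ in $F_k$ has rank at least $s_2$ for all $k\ge k_0$. This holds for some $k_0$ whenever $H$ has infinite rank. Let $H_k\le G_k$ be the preimage of the image of $H$ in $\bar G_k$. By part (2) of the proposition, $K^{(k)}_{j_k}\le H_k$ for $k>k_0$. Consider
\[
 \mathcal T(H)=\{w_k\mid H\text{ is not far from }\Sigma_{w_k}\text{ in }F_k\}.
\]
Suppose that $w_ki\in\mathcal T(H)$, where $i\in\{0,1\}$. As being far is persistent, $w_k\in\mathcal T(H)$, and $H$ is not far from $\Sigma_{w_ki}$ in $F_k^+$. So $\mathcal T(H)$ is a subtree of the binary tree. By (2), no vertex $w_k$ with $k\ge k_0$ has two children in it. Up to finitely many vertices, $\mathcal T(H)$ is therefore the union of a finite, possibly empty, set $\mathcal B(H)$ of infinite branches.

Let $\mu_k$ be the least value of $\den_n(H)$ for $Q_k\le Q\le Q_{k+1}$. By \eqref{eq:stable}, these densities may be computed for $H_{k+1}$ in $G_{k+1}$. For $k>k_0$, parts (3) and (4) give
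\begin{align*}
 \mu_k&\ge1-\epsilon_k&&\text{if }w_k\notin\mathcal T(H),\\
 |\mu_k-x_k|&\le\epsilon_k&&\text{if $w_k$ lies on a branch in }\mathcal B(H).
\end{align*}
These two cases cover all but finitely many $k$. Hence
\begin{equation}\label{eq:formula}
 \hdim_G^{\mathcal S}(H)=\varliminf_{k\to\infty}\mu_k=\min\bigl(\{1\}\cup\{x(\zeta)\mid\zeta\in\mathcal B(H)\}\bigr)\in X.
\end{equation}

\smallskip
\noindent\textsl{Every element of $X$ occurs.}
Given an infinite word $\zeta$, let $H\le G$ be the intersection of the descending chain of groups $\Sigma_w$, where $w$ runs through the prefixes of $\zeta$. Each $\Sigma_w$ maps onto the kernel of $\pi$ in $\bar G_1$. By compactness so does $H$, and we may take $k_0=1$ above. A subgroup of $\Sigma_w$ is never far from $\Sigma_w$, so $\mathcal T(H)$ contains the branch $\zeta$. As no vertex has two children in $\mathcal T(H)$, we get $\mathcal B(H)=\{\zeta\}$. By \eqref{eq:formula}, $\hdim_G^{\mathcal S}(H)=x(\zeta)$. Thus $\hspec^{\mathcal S}(G)=X$.
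\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depends}]
Let $G$ be the group just constructed for $X$. Let $W=\Z_p\mathbin{\hat\wr}\Z_p^{\,r-1}$, whose base group is the ring $R=\Z_p[\![T_1,\dots,T_{r-1}]\!]$, with maximal ideal $\mathfrak M$. We show that $G\times W$ has the required spectra.

For $\mathcal P$, we see from \eqref{eq:basic} that $\ell_n(W)=O(nQ^{r-1})$. By \eqref{eq:growth} this is $o(\ell_n(G))$. So every subgroup of $G\times W$ has the same dimension as its projection to $G$, and $\hspec^{\mathcal P}(G\times W)=X$.

For $\mathcal L$ we have $P_n(W)=\mathfrak M^{n-1}\rtimes p^{n-1}\Z_p^{\,r-1}$, and so $\ell_n(W)\sim n^r/r!$. By \eqref{eq:growth}, the densities of $R$ in $G\times W$ converge to $1$. Every finitely generated subgroup of $R$ has finite rank, hence dimension $0$. By \cite[Thm.~5.4]{KlThZu19}, if the densities of a subgroup converge to $\eta$ and all its finitely generated subgroups have dimension $0$, then the spectrum contains $[0,\eta]$. Therefore $\hspec^{\mathcal L}(G\times W)=[0,1]$.
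\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab94} A.\,G.~Abercrombie, Subgroups and subrings of profinite rings, \textit{Math.\ Proc.\ Camb.\ Phil.\ Soc.} \textbf{116} (1994), 209--222.

\bibitem{BaSh97} Y.~Barnea and A.~Shalev, Hausdorff dimension, pro-$p$ groups, and Kac--Moody algebras, \textit{Trans.\ Amer.\ Math.\ Soc.} \textbf{349} (1997), 5073--5091.

\bibitem{DDMS99} J.\,D.~Dixon, M.\,P.\,F.~du~Sautoy, A.~Mann and D.~Segal, \textit{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, Cambridge, 1999.

\bibitem{ErJa13} M.~Ershov and A.~Jaikin-Zapirain, Groups of positive weighted deficiency and their applications, \textit{J.\ Reine Angew.\ Math.} \textbf{677} (2013), 71--134.

\bibitem{GaGaKl20} O.~Garaialde Oca\~na, A.~Garrido and B.~Klopsch, Pro-$p$ groups of positive rank gradient and Hausdorff dimension, \textit{J.\ London Math.\ Soc.} \textbf{101} (2020), 1008--1040.

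\bibitem{HeKl22} I.~de las Heras and B.~Klopsch, A pro-$p$ group with full normal Hausdorff spectra, \textit{Math.\ Nachr.} \textbf{295} (2022), 89--102.

\bibitem{HeKlTh24} I.~de las Heras, B.~Klopsch and A.~Thillaisundaram, The lower $p$-series of analytic pro-$p$ groups and Hausdorff dimension, arXiv:2402.06876.

\bibitem{HeKlTh25} I.~de las Heras, B.~Klopsch and A.~Thillaisundaram, On the Hausdorff spectra of free pro-$p$ groups and certain $p$-adic analytic groups, arXiv:2505.16417.

\bibitem{Ke95} A.\,S.~Kechris, \textit{Classical descriptive set theory}, Springer-Verlag, New York, 1995.

\bibitem{KlTh19} B.~Klopsch and A.~Thillaisundaram, A pro-$p$ group with infinite normal Hausdorff spectra, \textit{Pacific J.\ Math.} \textbf{303} (2019), 569--603.

\bibitem{KlThZu19} B.~Klopsch, A.~Thillaisundaram and A.~Zugadi-Reizabal, Hausdorff dimensions in $p$-adic analytic groups, \textit{Israel J.\ Math.} \textbf{231} (2019), 1--23.

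\bibitem{Ol78} A.\,Yu.~Ol'shanskii, The number of generators and orders of Abelian subgroups of finite $p$-groups, \textit{Math.\ Notes} \textbf{23} (1978), 183--185.

\bibitem{RiZa10} L.~Ribes and P.~Zalesskii, \textit{Profinite groups}, 2nd ed., Springer-Verlag, Berlin, 2010.

\bibitem{Ri76} K.\,A.~Ribet, Galois action on division points of Abelian varieties with real multiplications, \textit{Amer.\ J.\ Math.} \textbf{98} (1976), 751--804.

\bibitem{Ri82} E.~Rips, Subgroups of small cancellation groups, \textit{Bull.\ London Math.\ Soc.} \textbf{14} (1982), 45--47.

\end{thebibliography}
\end{document}
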